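\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{noname}[theorem]{}
\numberwithin{equation}{theorem}
\newcommand{\PP}{\mathbf P}
\newcommand{\SO}{\mathcal O}
\newcommand{\SI}{\mathcal I}
\newcommand{\SE}{\mathcal E}
\newcommand{\SV}{\mathcal V}

\begin{document}

\title{The geography of canonically embedded surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we determine which pairs $(\chi,c_1^2)$ are the invariants of a surface with very ample canonical bundle, in the range $c_1^2\le(9-\varepsilon)\chi$ with $\chi$ large. Every pair with $2c_1^2\ge7\chi-27$ occurs, and does so for a simply connected surface. Below this line there are congruence obstructions, which we describe exactly. In the same range we solve Enriques' problem on birational canonical maps: every pair allowed by Castelnuovo's inequality belongs to a simply connected surface whose canonical map is a finite birational morphism.
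\end{abstract}

\maketitle

\section*{Introduction}

In \cite{GGP}, Gallego, Gonz\'alez and Purnaprajna single out two refinements of the geography problem for surfaces of general type. Given a pair $(\chi,c_1^2)$, is there a canonically embedded surface with these invariants? Is there at least one with birational canonical map? The second question goes back to Enriques \cite[Chapter VIII]{En}. By deforming canonical double covers, they produce finite birational canonical morphisms for seven pairs.

In this article we answer both questions for large invariants, outside an arbitrarily thin sector along the Bogomolov--Miyaoka--Yau line. Fix $\varepsilon>0$ and let $x,y$ be integers, with $y\le(9-\varepsilon)x$ and $x$ large in terms of $\varepsilon$. Our main result, Theorem~\ref{main}, says that \emph{a canonically embedded surface with $(\chi,c_1^2)=(x,y)$ exists if and only if one of the following holds:}
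\begin{enumerate}
\item[(A)] $2y\ge7x-27$;
\item[(B)] $7y\ge24x-96$ \emph{and} $y\equiv0\pmod 3$;
\item[(C)] $y\ge3x-10$ \emph{and} $y\equiv3x\pmod{10}$.
\end{enumerate}
The surface can be taken simply connected exactly when (A) or (B) holds or $y=3x-10$. Theorem~\ref{birational} says that a simply connected surface with finite birational canonical morphism exists if and only if $y\ge3x-10$. Thus the two questions have different answers. Among the pairs between the Castelnuovo and the Bogomolov--Miyaoka--Yau lines, ordered by $\chi$, birational canonical maps account for a set of density $1$ and canonical embeddings for a set of density $13/14$.

\medskip

We recall the earlier work. Surfaces on the Castelnuovo line were studied by Ashikaga and Konno \cite{AK}, and further canonically embedded surfaces arise as complete intersections and as divisors in scrolls (see \cite[Lemma 4.10]{GGP}). Ashikaga \cite{As1} obtained birational canonical maps in a sector adjacent to that line. With no condition on the canonical map, Persson \cite{Pe} and Chen \cite{Ch1} filled large regions with simply connected surfaces, and Roulleau and Urz\'ua \cite{RU} proved that the ratios $c_1^2/c_2$ of such surfaces are dense in $[2,3]$. The surfaces of \cite{RU} contain $(-2)$--curves, so their canonical bundle is not ample. Troncoso and Urz\'ua \cite{TU} conjectured density in $[1,3]$ for surfaces with ample canonical bundle and given fundamental group, and Falla Luza \cite{FL} proved density in $[1/2,2]$. Theorem~\ref{main} contains the simply connected case of their conjecture.

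\medskip

The necessity of (A), (B) or (C) is proved according to the following scheme:
\begin{enumerate}
\item[a)] show that a surface violating (A) has a pencil of bounded genus;
\item[b)] use slope inequalities to see that the genus is $3$ or $4$;
\item[c)] read the congruences from the relative canonical embedding.
\end{enumerate}
Part a) is a case of a conjecture of Reid \cite{Rd}, which predicts such pencils below the slope $c_1^2/\chi=4$. In Section~\ref{pencils} we prove what we need by running Castelnuovo's argument on a blow--up, after imposing many points of high multiplicity on the canonical system. Parts b) and c) occupy Section~\ref{small}.

\medskip

The surfaces are constructed in Sections~\ref{bundles}, \ref{triple} and~\ref{high}, as follows.

\medskip
\begin{center}
\begin{tabular}{|c|l|c|}\hline
slope $y/x$&surfaces&Proposition\\ \hline
$3$ to $7/2$&families of plane quartics&\ref{genus3}, \ref{finite}\\
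$24/7$ to $15/4$&families of canonical curves of genus $4$&\ref{genus4}\\
$15/4$ to $5.03$&triple covers of rational surfaces&\ref{genus5}, \ref{trigonal}\\
$5$ to $9$&triple covers of surfaces of slope near $9$&\ref{large}\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent The use of elliptic singularities and of triple covers with triple points to adjust invariants comes from Ashikaga \cite{As1,As2}. Our surfaces of slope near $9$ are a variant of those of \cite{RU}, which rest on Hirzebruch's arrangements of elliptic curves \cite{Hi}. We choose the branching so as to avoid the chains of $(-2)$--curves.

Section~\ref{consequences} contains the main theorems and an application to the moduli spaces studied in \cite{GGP}. Our results say nothing about small values of $\chi$, nor about sequences of pairs whose slope tends to $9$.

\section{Sufficient conditions for a pencil of bounded genus}\label{pencils}

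In this section we show that a surface with no fibration of small genus satisfies a stronger form of Castelnuovo's inequality.

\begin{noname}\label{setup}
{\bf Notation and conventions.}
\begin{enumerate}
\item We work over $\mathbf C$. Surfaces are smooth, connected and projective unless otherwise stated. A surface $X$ is \emph{canonically embedded} if $K_X$ is very ample. Its \emph{invariants} are $(\chi,K^2)=(\chi(\SO_X),K_X^2)$.
\item A pair $(x,y)$ is \emph{realized} if it is the pair of invariants of a simply connected, canonically embedded surface.
\item A \emph{fibration} is a morphism $f:X\to B$ onto a smooth curve, with connected fibers. We write $F$ for a fiber and $g,b$ for the genera of $F,B$. We put $K_f^2=K^2-8(g-1)(b-1)$ and $\chi_f=\chi-(g-1)(b-1)=\deg f_*\omega_f$.
\item Pullbacks of divisors are often denoted by the same letter. We write $E_T$ for the exceptional divisor of the blow--up of a finite set $T$.
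\end{enumerate}
\end{noname}

\begin{lemma}\label{jets}
Given $k\ge1$ and $\delta>0$, there is a constant $c$ with the following property. Assume that $K_X$ is ample, that $K^2>c$ and that $X$ has no fibration with $g\le c$. Then every subspace $V\subset H^0(K_X)$ of dimension at least $\delta K^2$ generates $k$--jets at a general point.
\end{lemma}

\begin{proof}
Otherwise $V$ is annihilated, on an open set, by a nonzero linear differential operator of order at most $k$. At a general point $p$, the symbol of this operator annihilates the leading form of every section in $V$. Its kernel on the binary forms of any given degree has dimension at most $k$. Hence, for $K^2$ large, some canonical divisor has multiplicity at least $\dim V/k-1\ge\delta K^2/2k$ at $p$. One of its components $C$ has multiplicity $\nu\ge1$ at $p$ and satisfies $K_X\cdot C\le(2k/\delta)\nu$.

Since $p$ is general, the pointed curves $(C,p)$ move in a family covering $X$. Then $C^2\ge\nu(\nu-1)$ by Ein and Lazarsfeld \cite[\S1]{EL}. For $K^2>8k^2/\delta^2$ the Hodge index theorem gives $C^2<\nu^2/2$. Thus $\nu=1$ and $C^2=0$, and the curves $C$ are the fibers of a fibration with $g\le1+k/\delta$.
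\end{proof}

\begin{theorem}\label{pencil}
For each $\lambda<11/3$ there is a constant $c$ such that every surface $X$ with ample and base--point--free canonical bundle and with $c<K^2\le\lambda p_g$ has a fibration with $g\le c$.
\end{theorem}

\begin{proof}
Choose $0<\theta<1$ with $\lambda<\min(4\theta,3+2\theta/3)$, then a large integer $m\equiv2\pmod3$, and then an integer $l$ much larger than $m$. These choices depend only on $\lambda$. Suppose that $X$ is a counterexample for a large $c$, so that Lemma~\ref{jets} applies with $k=l$ and $\delta=(1-\theta)/4$.

Call $(m_1,\dots,m_s)$ \emph{admissible} if $1\le m_i\le l$ and $\sum\binom{m_i+2}2\le\theta p_g$. For such a sequence and general points $p_1,\dots,p_s$, Lemma~\ref{jets} gives:
\begin{itemize}
\item[$(*)$] for each $i$, the canonical sections vanishing to order $m_j+1$ at every $p_j$, $j\ne i$, generate $l$--jets at $p_i$.
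\end{itemize}
A base point of $|K_X-\sum m_ip_i|$ other than the $p_i$ will be called \emph{unassigned}.

\smallskip
\noindent\emph{Step 1: there are finitely many unassigned base points.} Let $\mathcal B$ be a component, dominating $X^s$, of the set of $(p_1,\dots,p_s,p)$ such that $p$ is an unassigned base point. Near a general point of $\mathcal B$ we have, in local trivializations,
\begin{equation}\label{relation}
v(p)=\sum_{i\in I}(D_iv)(p_i)\qquad\text{for all }v\in H^0(K_X),
\end{equation}
where each $D_i$ is a nonzero combination of partial derivatives of order less than $m_i$. By $(*)$ the coefficients are unique, hence holomorphic on the image $\mathcal B_I$ of $\mathcal B$ in $X^I\times X$. Also $I\neq\emptyset$, because $|K_X|$ is base--point--free.

Suppose that there is an arc through a general point of $\mathcal B_I$ along which $p$ is constant and some $p_i$ has nonzero velocity. Differentiating \eqref{relation} gives a linear relation among the $m_j$--jets of canonical sections at the $p_j$. It is nontrivial, since its leading term at $p_i$ is the symbol of $D_i$ times the velocity. This contradicts $(*)$. Hence the last projection of $\mathcal B_I$ is generically finite, and $2|I|\le\dim\mathcal B_I\le2$. So $|I|=1$, and $\mathcal B_I\subset X\times X$ is a surface dominating both factors. This proves the claim.

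\smallskip
\noindent\emph{Step 2: if all $m_i\le m$, there are no unassigned base points.} Otherwise Step 1 gives a local biholomorphism $\phi\ne\mathrm{id}$ and an operator $D$ of order less than $m$ with $v\circ\phi=Dv$ for all $v\in H^0(K_X)$. A section vanishing to order $l$ at $p$ then vanishes to order at least $l-m$ at $\phi(p)$. Impose multiplicity $l$ at $s=\lfloor\theta p_g/\binom{l+2}2\rfloor$ general points of the domain of $\phi$. By Step 1 the resulting system has no fixed curve. Intersecting two members we get
\[K^2\ge s\bigl(l^2+(l-m)^2\bigr).\]
For $l$ and $p_g$ large the ratio of the right side to $p_g$ is close to $4\theta>\lambda$, a contradiction.

\smallskip
\noindent\emph{Step 3: Castelnuovo's argument.} Let $\widetilde X$ be the blow--up of $X$ at $s=\lfloor\theta p_g/\binom{m+2}2\rfloor-1$ general points, with exceptional divisor $E$. Put $n=(2m-1)/3$, $L=K_X-mE$ and $N=K_X-nE$, so that
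\[3N=K_{\widetilde X}+2L.\]
By Step 2 and $(*)$, $|L|$ is base--point--free. It is birational, by Step 2 applied to $(m,\dots,m,1)$. So two general members of $|L|$ meet in a set $\Gamma$ of $L^2=K^2-sm^2$ distinct points, whose monodromy is the full symmetric group (see \cite[III.1]{ACGH}).

Let $r$ be the number of conditions that $\Gamma$ imposes on $H^0(N)$. By monodromy, any $r$ points of $\Gamma$ impose independent conditions. If $L^2\le3r-2$, a product of three sections of $N$ would vanish at all points of $\Gamma$ but one. This is against the Cayley--Bacharach property of $\Gamma$ with respect to $K_{\widetilde X}+2L$. Thus $L^2\ge3r-1$.

The Koszul complex of $\Gamma$ and Serre duality give
\[h^0(\SI_\Gamma(N))\le2h^0(N-L)+h^1(N-2L)=2+h^1(2N).\]
Taking products of two sections as in $(*)$, we see that multiplicity $2n$ at the $p_i$ imposes independent conditions on $H^0(2K_X)$. As $H^1(2K_X)=0$, we get $h^1(2N)=0$. Hence $r\ge p_g-s\binom{n+1}2-2$, and
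\[K^2\ge3p_g+s\Bigl(m^2-3\tbinom{n+1}2\Bigr)-7.\]
For $m$ and $p_g$ large the ratio of the right side to $p_g$ is close to $3+2\theta/3>\lambda$, a contradiction.
\end{proof}

\section{Canonically embedded surfaces of small slope}\label{small}

The general fiber of a fibration on a canonically embedded surface is non--hyperelliptic of genus at least $3$. We will use Konno's inequalities \cite{Ko} for relatively minimal non--hyperelliptic fibrations: $7K_f^2\ge24\chi_f$ if $g=4$ (see also \cite{Ch2}), and $11K_f^2\ge40\chi_f$ if $g=5$. For higher genus the following rough bound suffices.

\begin{lemma}\label{slope}
A relatively minimal non--hyperelliptic fibration with $g\ge5$ satisfies $25K_f^2\ge88\chi_f$.
\end{lemma}

\begin{proof}
By Konno's inequality we may assume $g\ge6$. Let $\mu_1\ge\dots\ge\mu_g=\mu$ be the Harder--Narasimhan slopes of $f_*\omega_f$, with multiplicities; $\mu\ge0$ by Fujita's theorem. Put $\nu_i=\mu_i-\mu$ and $\nu=\sum\nu_i$. Then $\chi_f=g\mu+\nu$ and $\nu\le(g-1)\nu_1$. For a general fiber $F$, choose a basis $e_1,\dots,e_g$ of $V=H^0(K_F)$ adapted to the filtration. Let $V_i=\langle e_1,\dots,e_i\rangle$ and let $d_i$ be the degree of the moving part of $V_i$.

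Let $r_1<\dots<r_n=g$ be the ranks of the terms of the filtration. Xiao's inequality \cite{Xi} reads
\[K_f^2\ge(4g-4)\mu+\sum_{j<n}(d_{r_j}+d_{r_{j+1}})(\mu_{r_j}-\mu_{r_{j+1}}).\]
By Clifford's theorem $d_i\ge2i-1$ for $1<i<g$, so $d_{r_j}+d_{r_{j+1}}\ge4r_j-1$. Hence
\begin{equation}\label{xiao}
K_f^2\ge(4g-4)\mu+4\nu-\nu_1.
\end{equation}

We claim that $\dim U\cdot V\ge g+2(i-1)$ for any subspace $U\subset V$ of dimension $1\le i<g$. We use induction on $i$, the case $i=1$ being clear. If $U$ is not birational, then for $p$ general $U(-p)$ vanishes at a second point $p'$ of the fiber through $p$. Since $p+p'$ imposes two conditions on $U\cdot V$, the claim follows by induction. If $U$ is birational, let $D$ be its moving part and let $S$ consist of $i-2$ general points. The pencil $U(-S)$ has moving part $D-S$, and $h^0(K_F-D+S)=h^0(K_F-D)\le g-i$ by Clifford's theorem. The base--point--free pencil trick gives $\dim U(-S)\cdot V\ge g+i$. As $S$ imposes $i-2$ conditions on $U\cdot V$, the claim follows.

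By the claim and Noether's theorem, $H^0(2K_F)$ has a basis consisting of the $g$ products $e_1e_j$, two elements of $V_i\cdot V$ for each $1<i<g$, and one more element of $V\cdot V$. Harder--Narasimhan filtrations are compatible with tensor products, so
\[K_f^2+\chi_f=\deg f_*\omega_f^{\otimes2}\ge(6g-6)\mu+(g\nu_1+\nu)+2(\nu-\nu_1),\]
that is,
\begin{equation}\label{square}
K_f^2\ge(5g-6)\mu+2\nu+(g-2)\nu_1.
\end{equation}
Adding $18$ times \eqref{xiao} to $7$ times \eqref{square} we obtain, for $g\ge6$,
\[25K_f^2\ge(107g-114)\mu+86\nu+(7g-32)\nu_1\ge88g\mu+88\nu.\qedhere\]
\end{proof}

\begin{lemma}\label{lowgenus}
Let $X$ be canonically embedded, with invariants $(x,y)$, and let $f:X\to B$ be a fibration.
\begin{enumerate}
\item If $g=3$, then $y=3x+10(b-1)$.
\item If $g=4$, then $(x,y)$ satisfies {\rm(A)} or {\rm(B)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\SE=f_*\omega_f$. Then $X$ embeds in $\PP(\SE)$, and the tautological divisor $H$ restricts to $K_f$. The sheaves $f_*\omega_f^{\otimes k}$, $k\ge1$, commute with base change. If $g=3$, adjunction shows that $X$ has numerical class $4H-\chi_fF$. So $K_f^2=3\chi_f$, which is (1).

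Let $g=4$. We first show that \emph{every} fiber $F\subset\PP^3$ is a complete intersection. As $h^0(\omega_F^{\otimes2})=9$ and $h^0(\omega_F^{\otimes3})=15$, the curve $F$ lies on a quadric $q$ and on a cubic $c\notin(q)$. If they have a common factor, then $q=\ell\ell'$ and $c=\ell q'$ with $\ell'\nmid q'$. The section $\ell$ then gives a nonzero map $\SO_C\to\omega_F$, where $C=F\cap\{\ell'=q'=0\}$. But $\mathrm{Hom}(\SO_C,\omega_F)$ is dual to $H^1(\SO_C)$, which vanishes because $C$ is a subscheme of a plane conic. So $q=c=0$ is a complete intersection curve of degree $6$, and it equals $F$.

It follows that $\mathrm{Sym}^k\SE\to f_*\omega_f^{\otimes k}$ is surjective for all $k\ge1$. For $k=2$ the kernel is a line bundle $\mathcal L$ of degree $\alpha=4\chi_f-K_f^2$, which defines a family of quadrics $Q\supset X$. The cubics $c$ lift locally over $B$, so by flatness $X$ is a Cartier divisor on $Q$.

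If the general quadric has rank $4$, its discriminant gives $4\alpha\le2\chi_f$. Then $2K_f^2\ge7\chi_f$, that is, $2y\ge7x+27(b-1)$, and (A) holds.

Otherwise the rank is $3$, and $\mathcal L\subset\mathrm{Sym}^2\SE'$ for a subbundle $\SE'\subset\SE$ of rank $3$. The threefold $Q$ is singular along the section defined by $\SE'$. Being a smooth Cartier divisor on $Q$, the surface $X$ misses this section. Hence the projection $X\to\PP(\SE')$ is a morphism. It has degree $3$ onto its image and $K_X$ is the pullback of a line bundle, so $3$ divides $y$. Konno's inequality gives $7y\ge24x+96(b-1)$, and (B) holds.
\end{proof}

\begin{proposition}\label{necessary}
Let $X$ be canonically embedded with invariants $(x,y)$, $x$ sufficiently large. Then {\rm(A)}, {\rm(B)} or {\rm(C)} holds. If $X$ is regular, then {\rm(A)} or {\rm(B)} holds or $y=3x-10$.
\end{proposition}

\begin{proof}
Suppose that (A) fails. Since $x\le p_g+1$, we have $K^2<\frac72p_g$, and $K^2$ is large by Noether's inequality. Theorem~\ref{pencil} gives a fibration with $g\le c$, where $c$ is an absolute constant. If $g\ge5$, Lemma~\ref{slope} yields $25y\ge88x-112(c-1)$. This is impossible for large $x$, because $88/25>7/2$. So $g$ is $3$ or $4$, and Lemma~\ref{lowgenus} applies. If $X$ is regular, then $b=0$.
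\end{proof}

\section{Surfaces in projective bundles over a curve}\label{bundles}

We now start the constructions. To compute fundamental groups we use Bertini's theorem and the Lefschetz theorem of Goresky and MacPherson \cite[Part II, 1.1]{GM}, in the following form.

\begin{lemma}\label{lefschetz}
Let $W$ be a smooth connected quasi--projective threefold. Let $\psi:W\to\PP^N$ be a morphism, generically finite onto its image, with no fiber of dimension $2$. Then the preimage of a general hyperplane is smooth and connected, and has the same fundamental group as $W$.
\end{lemma}

\begin{noname}
{\bf Notation.} Let $\SV$ be a direct sum of line bundles on a curve $B$, of degrees $a_i$, and let $e=\sum a_i$. We call $\SV$ \emph{balanced} if the $a_i$ differ by at most $1$. We write $H$ for the tautological divisor of $\PP(\SV)$, whose direct image is $\SV$. If $B=\PP^1$, with coordinates $t_0,t_1$, we write $u_i\in H^0(H-a_iF)$ for the coordinates of the fibers. Throughout Sections~\ref{bundles} and~\ref{triple}, $x$ is a sufficiently large integer.
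\end{noname}

\begin{proposition}\label{genus3}
Let $y=3x+10(b-1)$ with $b\ge0$ and $2y\le7x$. There is a canonically embedded surface with invariants $(x,y)$, which is simply connected if $b=0$.
\end{proposition}

\begin{proof}
Take $B$ of genus $b$ and $\SV$ balanced of rank $3$ and degree $e=x+4(b-1)$. Since $b\le x/20+1$, both $\lfloor e/3\rfloor$ and $4\lfloor e/3\rfloor-e-2b+2$ exceed $2b$. So $H$ and $4H-\det\SV-K_B$ are very ample. A general member $X$ of the latter system has $K_X=H|_X$, $K^2=3e-2(b-1)=y$ and $\chi=e-4(b-1)=x$. By Lemma~\ref{lefschetz}, $\pi_1(X)=\pi_1(B)$.
\end{proof}

\begin{proposition}\label{genus4}
If $4y\le15x-68$ and {\rm(A)} or {\rm(B)} holds, then $(x,y)$ is realized.
\end{proposition}

\begin{proof}
Put $e=x-5$, $\alpha=4x-y-16$ and $\beta=y-3x+9$, so that $\alpha+\beta=e-2$. Let $\SV$ be ample of rank $4$ and degree $e$ on $\PP^1$. Let $X$ be a smooth complete intersection of $Q\in|2H-\alpha F|$ and a member of $|3H-\beta F|$. Then $K_X=H|_X$ is very ample, $K^2=6e-3\alpha-2\beta=y$ and $\chi=1+h^0(H)=x$. It remains to find such an $X$ that is simply connected.

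Assume (A), that is, $2\alpha\le e$. Take $\SV$ balanced and let $a=\lfloor e/4\rfloor$. If $\alpha\le2a$, a general $Q$ is smooth by Bertini's theorem. Otherwise $\alpha=2a+1$ and the degrees are $(a,a,a+1,a+1)$ or $(a,a+1,a+1,a+1)$. Then we take, respectively, the smooth divisors
\[u_0u_2+u_1u_3=0,\qquad u_0u_1+t_0u_2^2+t_1u_3^2=0.\]
In all cases $Q$ is rational. Since $4\beta\le3e-17$, we have $\beta<3a$. So $3H-\beta F$ is very ample and Lemma~\ref{lefschetz} applies to $Q$.

Assume now (B) but not (A). Then $\beta=3v$ with $x/7-2<v<x/6$. Take $\SV=\SV'\oplus\SO(v)$, with $\SV'$ balanced of rank $3$ and degree $e'=e-v$. All summands of $\SV'$ have degree greater than $v$. Moreover
\[2e'-3\alpha=(7y-24x+96)/3\ge0.\]
Let $a=\lfloor e'/3\rfloor$. There is a smooth conic bundle $S\in|2H-\alpha F|$ in $\PP(\SV')$. Indeed, either $\alpha\le2a$ and Bertini's theorem applies, or $\alpha=2a+1$, the degrees are $(a,a+1,a+1)$, and we take $u_0u_1+t_0u_2^2=0$.

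Let $Q\subset\PP(\SV)$ have the same equation as $S$, and let $\sigma$ be the section $u_0=u_1=u_2=0$. Then $Q\smallsetminus\sigma$ is a line bundle over $S$, so it is smooth and simply connected. The system $|3(H-vF)|$ is base--point--free, contracts $\sigma$ and embeds its complement. Its general member misses $\sigma$, and we apply Lemma~\ref{lefschetz} to $Q\smallsetminus\sigma$.
\end{proof}

The pairs excluded by Proposition~\ref{necessary} do occur if we ask only for a finite birational morphism.

\begin{proposition}\label{finite}
If $3x-10\le y\le7x/2$, there is a simply connected surface with invariants $(x,y)$ whose canonical map is a finite birational morphism.
\end{proposition}

\begin{proof}
Put $\tau=y-3x+10$ and $e=x-4+\tau$. Write $e=3z+8a-6$ with $1\le z\le8$. Since $\tau\le x/2+10$, we have $\tau\le3a$. Let $\gamma=z+2a-2$ and $P=\PP(\SO(\gamma+a)^{\oplus2}\oplus\SO(\gamma))$, with fiber coordinates $u_0,u_1,w$. This bundle has degree $e$.

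Choose pairwise independent linear forms $\ell_1,\ell_2,\ell_3$ in $u_0,u_1$. Choose forms $h_1,h_2,h_3$ in $t_0,t_1$, of degree at most $a$, whose product has $\tau$ distinct zeros and degree $\tau$. Let $Z$ consist of the $\tau$ points $w=\ell_i=h_i=0$. Let $U\subset H^0(2(H-\gamma F))$ be spanned by $w^2$ and the multiples of $h_i^2\ell_j\ell_k$, for $\{i,j,k\}=\{1,2,3\}$. The base scheme of $U$ is supported on $Z$, where its ideal is $(w^2,h_i^2,\ell_i)$.

Let $X_0$ be a general member of the system spanned by $H^0(zF)\cdot U\cdot U$. Its class is $4H-(e-2)F$, so $K_{X_0}=H|_{X_0}$, $\chi(\SO_{X_0})=e+4$ and $K_{X_0}^2=3e+2$. On $P\smallsetminus Z$ the system separates the fibers over $\PP^1$, is nonconstant on each of them and is finite on the general one. So $X_0\smallsetminus Z$ is smooth and simply connected by Lemma~\ref{lefschetz}.

At a point of $Z$ give $w,h_i,\ell_i$ the weights $1,1,2$. The initial term of the equation of $X_0$ is a general quadratic form in $w^2,h_i^2,\ell_i$. This is a simple elliptic singularity of type $\widetilde E_7$. It has geometric genus $1$ and is resolved by an elliptic curve of self--intersection $-2$, whose ideal is generated by the maximal ideal. Let $X$ be the minimal resolution and $E$ the exceptional divisor. Then $X$ is simply connected, $K_X=H-E$, and the invariants are $(e+4-\tau,3e+2-2\tau)=(x,y)$.

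The sheaf $\SI_Z(H-F)$ is generated by the multiples of $w$ and of the $\ell_ih_jh_k$. So $|K_X-F|$ is base--point--free and embeds the general fiber. Therefore the canonical map is a birational morphism, and any curve it contracts lies in a fiber. The components of $E$ have canonical degree $2$. Any other contracted curve would be a line through a point of $Z$, in a fiber of $P$. But the equation of $X_0$ vanishes to order exactly $4$ along the line $\ell_i=0$, and exactly $2$ along the other lines through the point. Hence the canonical morphism is finite.
\end{proof}

\section{Triple covers with very ample canonical bundle}\label{triple}

All the remaining surfaces come from the next proposition. It provides two local modifications, which preserve very ampleness and lower the invariants by $(1,3)$ and $(2,7)$. These two vectors generate $\mathbf Z^2$.

\begin{proposition}\label{cover}
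Let $\Sigma$ be a simply connected surface and let $Z,R\subset\Sigma$ be disjoint sets of $\tau$ and $\rho$ points. Let $G,A$ be divisors with $A$ nef and $G^2>4\rho$, and put $L=K_\Sigma+G+A$. Assume that
\begin{enumerate}
\item $\SI_Z^j\SI_R^2(G+jA)$ is globally generated for $0\le j\le3$;
\item $L-E_R$ is very ample on the blow--up of $R$, and $L+A-E_R-E_Z$ is very ample on the blow--up of $R\cup Z$.
\end{enumerate}
Then the following pair is realized:
\begin{align*}
\chi&=3\chi(\SO_\Sigma)+\tfrac12L\cdot(G+A)+\tfrac12(L+A)\cdot(G+2A)-\tau-2\rho,\\
K^2&=3(L+A)^2+G\cdot(2L+A)-3\tau-7\rho.
\end{align*}
\end{proposition}

\begin{proof}
Replacing $\Sigma$ by the blow--up of $R$ and $G$ by $G-2E_R$, we may assume $R=\emptyset$. Let $\xi$ be the tautological divisor of $\PP(\SO_\Sigma\oplus\SO_\Sigma(A))$, with fiber coordinates $w\in H^0(\xi)$ and $w'\in H^0(\xi-A)$. Place $Z$ on the section $w=0$, and let $W$ be the blow--up of these $\tau$ points, with exceptional divisor $E$. By (1), the sections
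\[\sum_{j=0}^3c_jw^{3-j}w'^j,\qquad c_j\in H^0(\SI_Z^j(G+jA)),\]
generate $\SO_W(3\xi+G-3E)$. Let $X$ be the zero locus of a general one.

This system defines a generically finite morphism, since $G$ is big and base--point--free. It has positive degree on the exceptional planes and on the fibers over $\Sigma\smallsetminus Z$. So a divisor contracted to a point must dominate $\Sigma$. On such a divisor one of $w,w'$ is not identically zero. Both $c_0$ and $c_3$ range over spaces of dimension at least $2$, so the divisor is not contracted. By Lemma~\ref{lefschetz}, $X$ is smooth and simply connected.

We have $K_W+X=\xi+L-E$, whose sections are
\[H^0(L)\,w\ \oplus\ H^0(\SI_Z(L+A))\,w'.\]
The first summand vanishes exactly along the strict transform $S$ of $w=0$, which is the blow--up of $\Sigma$ at $Z$. By (2) the second summand embeds $S$. So we get a morphism $\psi$ that is immersive along $S$ and separates each point of $S$ from all other points of $W$.

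On $W\smallsetminus S$ the first summand recovers the projection to $\Sigma$. Over $\Sigma\smallsetminus Z$ the second one recovers the fiber coordinate $w'/w$. Over a point of $Z$, with local parameters $s_1,s_2$, set $w'=1$ and use the coordinates $s_1/w$, $s_2/w$, $w$. Here $\psi$ recovers $s_1$, $s_2$, $s_1/w$ and $s_2/w$. So $\psi$ is injective and immersive away from the strict transforms of the fibers over $Z$. These curves have intersection number $0$ with $X$, so $X$ misses them. Hence $K_X$ is very ample.

Finally $\chi(K_X)=\chi(L)+\chi(\SI_Z(L+A))+\chi(\SO_\Sigma)$, and $K_X^2=(\xi+L-E)^2\cdot(3\xi+G-3E)$ with $\xi^2=A\cdot\xi$. This gives the invariants.
\end{proof}

To check (2) we use two facts. First, if $D$ is very ample and $\SI_T(D')$ is globally generated, then $D+D'-E_T$ is very ample. Second, Reider's theorem \cite{Re}: if $N$ is nef and $N^2\ge10$, then $K+N$ is very ample unless some effective divisor $D$ has $(N\cdot D,D^2)$ equal to $(0,-1)$, $(0,-2)$, $(1,0)$, $(1,-1)$ or $(2,0)$.

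\begin{proposition}\label{genus5}
If $4y\ge15x-67$ and $y\le4x-19$, then $(x,y)$ is realized.
\end{proposition}

\begin{proof}
Write $4y-15x+68=z+3\tau$ with $1\le z\le3$ and $\tau\ge0$. Put $a=4x-y-16-z+\tau$. Then $a\ge\tau$ and
\begin{equation}\label{five}
x=4a+5z-4-\tau,\qquad y=15a+19z-32-3\tau.
\end{equation}
In particular $a$ is large. Let $\Sigma=\mathbf F_e$, where $e\in\{0,1\}$ has the parity of $a$, and let $C_0$ be a section with $C_0^2=-e$. Put
\[A=C_0+\tfrac{a+e}2F,\qquad G=2C_0+(z+e)F.\]
Then $A^2=a$, $A\cdot G=a+z$ and $G^2=4z$. The divisor $G$ is base--point--free, and $A$ and $L=A+(z-2)F$ are very ample. Let $R=\emptyset$ and let $Z$ consist of $\tau$ points on a smooth member of $|A|$. The sequence $0\to\SO_\Sigma\to\SI_Z(A)\to\SO_{\PP^1}(a-\tau)\to0$ shows that $\SI_Z(A)$ is globally generated. So Proposition~\ref{cover} applies, and it gives the invariants \eqref{five}.
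\end{proof}

\begin{proposition}\label{trigonal}
If $4x-18\le y\le5.03\,x$, then $(x,y)$ is realized.
\end{proposition}

\begin{proof}
Let $\Sigma=\PP^1\times\PP^1$, with $F=(0,1)$. Fix $n\ge4$ and $r=\lfloor n/3\rfloor$. Take $G=(n,z)$ and $A=(0,a)$, and assume
\begin{equation}\label{range}
\rho\ge0,\qquad z\ge2\rho+3,\qquad0\le\tau\le(r+1)a.
\end{equation}
Choose $r+1$ distinct lines $\ell_i=0$ of class $(1,0)$. Place the points of $Z\cup R$ on them, in distinct fibers, with at most $a$ points of $Z$ on each line.

Let $T\subset Z\cup R$ have at most $d$ points on each line, cut out by forms $h_i(t_0,t_1)$. The multiples of the forms $h_i\prod_{j\ne i}\ell_j$ generate $\SI_T(r,d)$. Now $\SI_Z^j\SI_R^2$ is a product of at most three of the ideals $\SI_{Z\cup R}$, $\SI_Z$, $\SI_R$, so it is generated in bidegree $(3r,ja+2\rho)$. This proves condition (1) of Proposition~\ref{cover}.

The divisors in condition (2) have the form $K+N$, with $N=G+A-2E_R$ or $N=G+2A-2E_{R\cup Z}$. By the above, $N-3F$ is nef. So $N^2\ge3n\ge12$, and $N$ has degree at least $3$ on horizontal curves. It has degree $n$ on irreducible fibers. The components of the reducible fibers are $(-1)$--curves, of degree $2$ or $n-2$. Thus Reider's theorem gives (2).

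With $c=2z+3a$, the resulting invariants satisfy
\[\chi=(n-1)c-2n+3-\tau-2\rho,\qquad K^2-3\chi=(2n-5)c-10n+15-\rho.\]
Given $(x,y)$, solve the second equation for $c$ and $0\le\rho<2n-5$. Then solve the first one for $\tau$. Choose $z\in\{2\rho+3,2\rho+4,2\rho+5\}$ so that $a=(c-2z)/3$ is an integer. Up to bounded terms, $(x,y)=a(3n-3,15n-24)-\tau(1,3)$. So \eqref{range} holds for large $x$ whenever $y/x$ stays in a compact subset of
\[\Bigl(\frac{5n-8}{n-1},\ \frac{15n-27-3r}{3n-4-r}\Bigr).\]
For $n=4,5,6,12$ these intervals are $(4,\frac{30}7)$, $(\frac{17}4,\frac92)$, $(\frac{22}5,\frac{19}4)$ and $(\frac{52}{11},\frac{141}{28})$, and they cover $(4,5.03]$. Finally, for $n=4$ we have exactly $\tau=y-4x+20-\rho$ with $\rho\le2$. So $\tau\ge0$ as soon as $y\ge4x-18$, which takes care of the slopes near $4$.
\end{proof}

\section{Surfaces near the Bogomolov--Miyaoka--Yau line}\label{high}

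To reach the higher slopes we need simply connected surfaces of slope near $9$ that carry a small divisor with very ample adjoint.

\begin{proposition}\label{base}
For each $n>1$ with $n\equiv1\pmod6$ there are a simply connected surface $Y$ and a divisor $M$ on $Y$ such that
\begin{enumerate}
\item $|M|$ defines a birational morphism and $K_Y+3M$ is very ample;
\item $K_Y^2=n^5+O(n^4)$, $\chi(\SO_Y)=n^5/9+O(n^4)$, $K_Y\cdot M=O(n^4)$ and $M^2=O(n^3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a cyclic cover.} Let $\omega$ be a primitive cube root of $1$, $C=\mathbf C/\mathbf Z[\omega]$ and $J=C\times C$. Consider the homomorphisms $J\to C$ given by
\[\lambda_0=z_1,\quad\lambda_1=z_2,\quad\lambda_2=z_1+z_2,\quad\lambda_3=z_1-\omega z_2,\]
with kernels $T_i$. Any two of them define an isomorphism $J\to C^2$. Let $P\subset C\smallsetminus C[n]$ be a union of $n$ free orbits of multiplication by $\omega$, and put
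\[D_+=\sum_{i=1}^3\lambda_i^*C[n],\qquad D_-=\lambda_0^*(3C[n]+P).\]
The support of $D_++D_-$ has ordinary quadruple points at the $n^4$ points of $J[n]$. Its other singularities are $9n^3$ nodes, lying over $P$. At each of these points $D_+$ and $D_-$ have the same multiplicity. Let $\widetilde J$ be the blow--up of all of them. The strict transforms $\widetilde D_\pm$ are supported on a disjoint union $\Delta$ of elliptic curves, and $\widetilde D_+-\widetilde D_-$ is the pullback of $D_+-D_-$.

Let $\psi,\vartheta$ be functions on $C$ with divisors $C[n]-n^2[0]$ and $P-3n[0]$. They are invariant under $\omega$, because their divisors are invariant and their orders at $0$ are multiples of $3$. The function
\[\phi=\frac{\psi(\lambda_1)\psi(\lambda_2)\psi(\lambda_3)}{\psi(\lambda_0)^3\,\vartheta(\lambda_0)}\]
has divisor $\widetilde D_+-\widetilde D_--nT$ on $\widetilde J$, where $T=n(T_1+T_2+T_3)-3(n+1)T_0$ is pulled back from $J$. Let $Y_0$ be the normalization of $\widetilde J$ in the extension $w^n=\phi$. It is totally ramified over $\Delta$ and \'etale elsewhere, hence smooth. The pullback of $\widetilde D_\pm$ is $nR_\pm$, where $R_+$ and $R_-$ are disjoint, and $\operatorname{div}w=R_+-R_--T$.

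On $\widetilde J$ we have $K_{\widetilde J}^2=-c_2(\widetilde J)=-n^4-9n^3$ and $K_{\widetilde J}\cdot\Delta=-\Delta^2=4n^4+18n^3$. Therefore
\begin{equation}\label{chern}
K_{Y_0}^2=n\bigl(K_{\widetilde J}+(1-\tfrac1n)\Delta\bigr)^2=3n^5+O(n^4),\qquad c_2(Y_0)=n^5+9n^4.
\end{equation}

\smallskip
\noindent\emph{Step 2: the map $\pi_1(Y_0)\to\pi_1(J)$ is an isomorphism.} The map $Y_0\to C$ induced by $\lambda_0$ has connected fibers. Each fiber has a reduced component; over $C[n]\cup P$, take the preimage of an exceptional curve. So the kernel of the surjection $\pi_1(Y_0)\to\pi_1(C)$ is the image of the fundamental group of a general fiber (see \cite[Lemma 1.5]{No}). The fiber over a point of $P$ is a retract of a neighborhood, which contains general fibers. Hence its fundamental group has the same image. This fiber is an elliptic curve with smooth rational curves attached, each at one point. Its fundamental group therefore maps isomorphically to the kernel of $\pi_1(J)\to\pi_1(C)$, and the claim follows.

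\smallskip
\noindent\emph{Step 3: the quotient.} Multiplication by $\omega$ lifts to an automorphism $\sigma$ of $Y_0$ of order $3$ that fixes $w$. On $J$ it has nine fixed points. The exceptional curve over $0$ is fixed pointwise in $\widetilde J$. On its preimage $\Phi\subset Y_0$, which is irreducible, $\sigma$ acts as a covering transformation. Since $3\nmid n$, it acts trivially.

Each of the other eight fixed points lies on exactly one $T_i$ and is not blown up. So it has a single preimage in $Y_0$, fixed by $\sigma$. As $n\equiv1\pmod3$, $\sigma$ acts on the tangent plane there as the scalar $\omega$. Let $Y_1$ be the blow--up of these eight points. Then $Y=Y_1/\langle\sigma\rangle$ is smooth, and the eight exceptional curves give disjoint $(-3)$--curves on $Y$. Since $\Phi^2=-n$ and $K_{Y_0}\cdot\Phi=3n-4$, the values of $K_Y^2$ and $\chi(\SO_Y)$ follow from \eqref{chern}.

By Step 2, $Y$ is the quotient of the simply connected manifold $Y_1\times_J\mathbf C^2$ by $\mathbf Z[\omega]^2\rtimes\langle\sigma\rangle$. This group is generated by the lifts of $\sigma$. Each lift fixes a point of $\mathbf C^2$, and $\sigma$ has a fixed point in $Y_1$ over every fixed point of $J$. So each lift has a fixed point, and $Y$ is simply connected by Armstrong's theorem \cite{Ar}.

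\smallskip
\noindent\emph{Step 4: the divisor $M$.} Let $H=9n\sum T_i$. Both $H$ and $H+T$ are very ample on $J$. On $Y_0$ consider the $\sigma$--invariant divisor
\[N=R_++H\sim R_-+H+T.\]
The two expressions show that $|N|$ is base--point--free. They also show that it is birational, since ratios of sections generate $\mathbf C(J)(w)$. Moreover $N$ has positive degree on the curves not contracted in $J$, and the contracted ones meet $R_+$. So $N$ is ample. We have
\begin{align*}
N^2&=D_+\cdot(H+T)+D_-\cdot H+nH\cdot(H+T)=O(n^3),\\
K_{Y_0}\cdot N&=\bigl(K_{\widetilde J}+(1-\tfrac1n)\Delta\bigr)\cdot(\widetilde D_++nH)=O(n^4).
\end{align*}

Let $M$ be the norm of $N$ from $Y_1$ to $Y$. The norms of the sections of $N$ have no common zero, and they separate a general point of $Y$ from every other point. So $|M|$ defines a birational morphism. Also $M^2=3N^2$ and $K_Y\cdot M=(K_{Y_0}-2\Phi)\cdot N$, which completes the proof of (2). The only curves orthogonal to $M$ are the eight $(-3)$--curves. Hence a nonzero effective divisor $D$ with $3M\cdot D\le2$ has $D^2\le-3$, and $K_Y+3M$ is very ample by Reider's theorem.
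\end{proof}

\begin{proposition}\label{large}
Let $I\subset(5,9)$ be a compact interval. Every pair $(x,y)$ with $y/x\in I$ and $x$ sufficiently large is realized.
\end{proposition}

\begin{proof}
Take $Y$ and $M$ as in Proposition~\ref{base}, with $n$ large. Let $\Sigma$ be a general member of $|M+bF|$ on $Y\times\PP^1$, where now $b$ is any positive integer. It is smooth and simply connected by Lemma~\ref{lefschetz}. Fix $d\ge3$ and put $A=0$ and $G=dM+zF$.

Choose $Z$ and $R$ general and let $s=\tau+\rho$. The points lie in distinct fibers over $\PP^1$, and over the open set where the morphism given by $|M|$ is an isomorphism. So $\SI_T(M+sF)$ is globally generated for every $T\subset Z\cup R$. For $z\ge3s+3$ this gives condition (1) of Proposition~\ref{cover}, as in the proof of Proposition~\ref{trigonal}. It also gives condition (2), because
\[L=(K_Y+3M+F)+(M+sF)+(d-3)M+(b+z-s-3)F.\]
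Clearly $G^2>4\rho$.

Put $u=(K_Y+M)\cdot M$, $v=M^2$, $h=\chi(\SO_Y)+u/2$ and $k=(K_Y+M)^2+2u$. These numbers are positive. On $\Sigma$ we have
\begin{gather*}
\chi(\SO_\Sigma)=bh-u/2,\quad K_\Sigma^2=bk-4u,\quad K_\Sigma\cdot M=b(u+v)-2v,\\
K_\Sigma\cdot F=u,\quad M^2=bv,\quad M\cdot F=v.
\end{gather*}
So Proposition~\ref{cover} realizes the pairs
\[b\,\mathbf p_d+z\,\mathbf q_d+\mathbf c_d-\tau(1,3)-\rho(2,7),\]
where $\mathbf c_d$ does not depend on $b,z,\tau,\rho$, and
\begin{align*}
\mathbf p_d&=\bigl(3h+d(u+v)+d^2v,\ 3k+8d(u+v)+5d^2v\bigr),\\
\mathbf q_d&=(u+2dv,\ 8u+10dv).
\end{align*}
Let $\alpha_d$ and $\beta_d$ be the slopes of $\mathbf q_d$ and $\mathbf p_d$. For large $n$ we have $k\ge8h$, and then
\begin{equation}\label{overlap}
\alpha_d=5+\frac{3u}{u+2dv},\qquad\beta_d>5+\frac{3u}{u+dv}.
\end{equation}

In particular $\mathbf p_d$ and $\mathbf q_d$ span a subgroup of finite index in $\mathbf Z^2$. Since $(1,3)$ and $(2,7)$ generate $\mathbf Z^2$, bounded values of $\tau,\rho\ge0$ reach all its cosets. Hence $(x,y)$ is realized for large $x$ whenever $y/x$ stays in a compact subset of $(\alpha_d,\beta_d)$, for then the solutions $b$ and $z$ are large.

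By \eqref{overlap}, $\alpha_d$ decreases to $5$ and $\beta_{d+1}>\alpha_d$. So the intervals $(\alpha_d,\beta_d)$ with $d\ge3$ cover $(5,\beta_3)$. By Proposition~\ref{base}, $\beta_3\to9$ as $n\to\infty$. Fix $n$ with $I\subset(5,\beta_3)$. The result follows from the compactness of $I$.
\end{proof}

\section{Consequences for the geography and the moduli}\label{consequences}

We now put together the results of the previous sections.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an $x_0$ such that the following holds for all integers $x\ge x_0$ and $y\le(9-\varepsilon)x$.
\begin{enumerate}
\item There is a canonically embedded surface with invariants $(x,y)$ if and only if one of the conditions {\rm(A)}, {\rm(B)}, {\rm(C)} of the introduction holds.
\item There is a regular one if and only if {\rm(A)} or {\rm(B)} holds or $y=3x-10$. In that case there is a simply connected one.
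\end{enumerate}
\end{theorem}

\begin{proof}
Necessity is Proposition~\ref{necessary}. A pair satisfying (A) or (B) is realized by
\begin{itemize}
\item Proposition~\ref{genus4}, if $4y\le15x-68$;
\item Proposition~\ref{genus5}, if $4y\ge15x-67$ and $y\le4x-19$;
\item Proposition~\ref{trigonal}, if $4x-18\le y\le5.03\,x$;
\item Proposition~\ref{large}, if $5.03\,x\le y\le(9-\varepsilon)x$.
\end{itemize}
The pairs satisfying (C) but not (A) are given by Proposition~\ref{genus3}.
\end{proof}

\begin{theorem}\label{birational}
For every $\varepsilon>0$ there is an $x_0$ such that, for integers $x\ge x_0$ and $y\le(9-\varepsilon)x$, the following are equivalent:
\begin{enumerate}
\item $y\ge3x-10$;
\item some minimal surface with invariants $(x,y)$ has birational canonical map;
\item some simply connected surface with invariants $(x,y)$ has a finite birational morphism as canonical map.
\end{enumerate}
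\end{theorem}

\begin{proof}
Clearly (3) implies (2). Castelnuovo's inequality $K^2\ge3p_g-7$ shows that (2) implies (1). Finally (1) implies (3), by Proposition~\ref{finite} if $2y\le7x$ and by Theorem~\ref{main} otherwise.
\end{proof}

By Theorem~\ref{main}, the invariants of canonically embedded surfaces have density $1/10$ among the pairs of slope between $3$ and $24/7$. They have density $2/5$ between $24/7$ and $7/2$, and density $1$ between $7/2$ and $9$. This gives the value $13/14$ stated in the introduction. For the missing pairs, Proposition~\ref{finite} provides finite birational canonical morphisms that cannot be deformed to canonical embeddings.

\medskip

We end with the moduli spaces considered in \cite{GGP}. Let $d\ge7$ and $1\le s\le\frac15d^2+\frac{13}{10}d+\frac{21}{10}$. By \cite[Theorem 3.18]{GGP}, the moduli space of regular surfaces of general type with
\[\chi=\tfrac12d^2+\tfrac32d-s+2,\qquad K^2=2d^2-2s\]
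has a component whose general surface has a canonical morphism of degree $2$. In \cite[Theorem 4.11]{GGP} a second component is found for infinitely many $(d,s)$, whose invariants lie on certain lines. In fact it almost always exists.

\begin{corollary}
For all but finitely many $(d,s)$ as above, this moduli space has another component, whose general point corresponds to a simply connected, canonically embedded surface.
\end{corollary}

\begin{proof}
As $d\to\infty$, $\chi$ tends to infinity and the slopes $K^2/\chi$ accumulate only in $[4,16/3]$. So Theorem~\ref{main} applies. Since $p_g$ and $\pi_1$ are deformation invariants, being simply connected and canonically embedded is an open condition.
\end{proof}

\begin{question}
Is there a constant $c$ such that Theorem~\ref{main} remains true, for $x$ large, with $y\le9x-c$ in place of $y\le(9-\varepsilon)x$?
\end{question}

\end{document}
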